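\documentclass[a4paper,11pt]{amsart}

\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}

\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\Z{\mathbb Z}
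\def\Q{\mathbb Q}
\def\A{\mathbb A}
\def\OO{\mathcal O}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}

\begin{document}

\title{Tate--Shafarevich groups of generic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct abelian varieties over $\Q$ with Mumford--Tate group $\GSp_{2g}$, irreducible $p$-torsion, and an element of order $p$ in the Tate--Shafarevich group. This answers a question of Flynn and Shnidman. For odd $p$, the examples are Jacobians of hyperelliptic curves of genus $p-1$. Using curves on a quadric, we also show that over any number field, every finite abelian group is a direct summand of the Tate--Shafarevich group of a Jacobian with these genericity properties.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. The torsors under $A$ having points over every completion of $K$ form the Tate--Shafarevich group
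$$\Sha(A)=\ker\Big(H^1(K,A)\to\prod_v H^1(K_v,A)\Big).$$
Fix a prime $p$. Kloosterman \cite{Kl}, Clark and Sharif \cite{CS} and Creutz \cite{Cr} constructed elements of order $p$ in such groups over number fields whose degree grows with $p$. Weil restriction then gives examples over $\Q$. Shnidman and Weiss \cite{SW} found, for every $p$, geometrically simple examples over $\Q$, starting from Eisenstein quotients of modular Jacobians. Flynn and Shnidman \cite{FS} later showed that, for $p\geq7$, the group $\Sha(A)[p]$ is unbounded among geometrically simple $A/\Q$ of dimension
$$g=p-1.$$

The varieties of \cite{SW} and \cite{FS} are special in two ways. Their geometric endomorphism rings have rank $g$, and $A[p]$ is a reducible Galois module: the classes come from an isogeny. The following question is left open in \cite[\S1.1]{FS}.

\begin{question}[Flynn, Shnidman]\label{Q}
Given a prime $p$, is there an abelian variety $A/\Q$ with $\Sha(A)[p]\neq0$ which is generic, in the sense that its Mumford--Tate group is $\GSp_{2g}$ and $A[p]$ is an irreducible Galois module?
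\end{question}

For some small primes, including $p=2$, individual elliptic curves provide examples (see \cite{CM}). Our first result treats all odd primes, in the same dimension as \cite{FS}.

\begin{thma}
Let $K$ be a number field and $n\geq3$ an odd integer. There are infinitely many hyperelliptic curves over $K$ of genus $g=n-1$, pairwise non-isomorphic over $\overline K$, whose Jacobian $J$ has the following properties:
\begin{enumerate}
\item $(\Z/n\Z)^2$ is a direct summand of $\Sha(J)$;
\item the Mumford--Tate group of $J$ is $\GSp_{2g}$, and so $\End J_{\overline K}=\Z$;
\item for every prime $p\mid n$, the image of Galois on $T_pJ$ contains $\Sp_{2g}(\Z_p)$.
\end{enumerate}
\end{thma}

These curves have equations
$$F_1(x)(w-1)(w-c)=t\,F_2(x)\,w,$$
where $F_1$ and $F_2$ define cyclic extensions of $K$ of degree $n$.

With curves of bidegree $(n,n)$ in $\PP^1\times\PP^1$, one can prescribe an arbitrary group.

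\begin{thmb}
Let $K$ be a number field and $G$ a finite abelian group of order $n\geq2$. There are infinitely many curves over $K$ of genus $g=(n-1)^2$, pairwise non-isomorphic over $\overline K$, whose Jacobian $J$ has the following properties:
\begin{enumerate}
\item $G$ is a direct summand of $\Sha(J)$;
\item the Mumford--Tate group of $J$ is $\GSp_{2g}$;
\item for every prime $p\mid n$, the Galois module $J[p]$ is absolutely irreducible.
\end{enumerate}
\end{thmb}

\begin{corollary}
Question \ref{Q} has a positive answer for every prime $p$. Moreover, $\Sha(A)[p]$ is unbounded among generic principally polarized abelian varieties over $\Q$.
\end{corollary}

The results are unconditional; finiteness of $\Sha$ is not assumed. Unlike in \cite{FS}, the dimension in the last assertion grows with the rank of $\Sha(A)[p]$. We do not settle the older problem of finding, for every $p$, an elliptic curve over $\Q$ with $\Sha[p]\neq0$.

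In place of an isogeny, we use two functions on the curve whose divisors are norms from two abelian extensions of $K$. They define classes in $H^1(K,J)$ without forcing any structure on the torsion of $J$. As in Cassels \cite{Ca} and in Fisher's appendix to \cite{FS}, the classes are shown to be non-zero by means of the Cassels--Tate pairing. We compute it with the definition of Poonen and Stoll \cite{PS}, and find that it depends only on the valuations of one algebraic number, which can be prescribed. Enough parameters remain to apply Ekedahl's sieve and Hilbert's irreducibility theorem.

\section{A formula for the Cassels--Tate pairing}

\subsection{Divisors which are norms}\label{setup}

Let $G$ be a finite abelian group of order $n$, written multiplicatively, and let $\widehat G=\Hom(G,\Q/\Z)$. Fix a decomposition
$$G=\langle g_1\rangle\times\dots\times\langle g_r\rangle,$$
where $g_k$ has order $n_k\geq2$. Let $L_1,L_2$ be linearly disjoint Galois extensions of $K$ with group $G$. Put $M=L_1L_2$, so that $\Gal(M/K)=G\times G$, the $i$-th factor acting on $L_i$. Throughout, ``split'' means ``completely split''.

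Let $C$ be a smooth projective geometrically connected curve over $K$, with Jacobian $J$. We assume given:
\begin{itemize}
\item for $i=1,2$, a function $f_i\in K(C)^*$ and a divisor $D_i$ of degree zero, supported on $C(L_i)$, such that
$$\dv f_i=ND_i:=\sum_{g\in G}gD_i,$$
the conjugates of $D_1$ being disjoint from those of $D_2$;
\item an element $u\in M^*$ such that
\begin{equation}\label{norms}
N_{M/L_2}(u)=f_1(D_2),\qquad N_{M/L_1}(u)=f_2(D_1).
\end{equation}
\end{itemize}

We view $\Z[G]D_i$ as a free $\Z[G]$-module of rank one mapping to the group of divisors. The formula
$$[gD_1,hD_2]=(g,h)u$$
defines a Galois equivariant bilinear pairing $\Z[G]D_1\times\Z[G]D_2\to M^*$. By \eqref{norms},
\begin{equation}\label{extends}
[ND_1,E_2]=f_1(E_2),\qquad [E_1,ND_2]=f_2(E_1)\qquad (E_i\in\Z[G]D_i).
\end{equation}

The divisor $D_i$ gives an equivariant map $\Z[G]/\Z N\to J(L_i)$. Since $H^1(G,\Z[G]/\Z N)\simeq H^2(G,\Z)\simeq\widehat G$, we get homomorphisms
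$$\alpha_i:\widehat G\to H^1(K,J),\qquad i=1,2.$$
Here are representatives. For $\chi\in\widehat G$, let $\tilde\chi:G\to\Q\cap[0,1)$ be its lift, and set
\begin{equation}\label{cochain}
\xi=\sum_{g\in G}\tilde\chi(g^{-1})\,gD_1,\qquad \fa_\sigma=\tilde\chi(\sigma)ND_1-(\sigma-1)\xi .
\end{equation}
The coefficient of $gD_1$ in $\fa_\sigma$ is the integer $\tilde\chi(\sigma)+\tilde\chi(g^{-1})-\tilde\chi(g^{-1}\sigma)$. We have $\fa_1=0$ and $d\fa=d\tilde\chi\cdot\dv f_1$. Thus $\fa$, inflated to the absolute Galois group, is a cochain of divisors representing $\alpha_1(\chi)$. We write $\fb$ for the analogous cochain representing $\alpha_2(\psi)$, $\psi\in\widehat G$.

\subsection{Local triviality}

Clearly $\alpha_i$ vanishes at every place which splits in $L_i$. Ramified primes will be handled by the next lemma.

\begin{lemma}\label{ram}
Let $v$ be a prime of $K$ such that $C_{K_v}$ has a divisor of degree prime to $n$, and let $i\in\{1,2\}$. Suppose that for every closed point $P$ of $C_{K_v}$ outside the conjugates of $D_i$, either $f_i(P)$ is an $n$-th power in the residue field $K_v(P)$, or $L_i$ embeds in $K_v(P)$ over $K$. Then $\alpha_i$ vanishes at $v$.
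\end{lemma}

\begin{proof}
The Tate pairing $H^1(K_v,J)\times J(K_v)\to\Q/\Z$ is perfect. Let $Z$ be a $K_v$-rational divisor of degree zero disjoint from the conjugates of $D_i$. By Lichtenbaum \cite{Li}, the pairing of $\alpha_i(\chi)$ with $Z$ is, up to sign, the invariant of the cocycle $f_i(Z)^{d\tilde\chi}$, that is, the norm residue symbol $(\chi,f_i(Z))_v$. By hypothesis each $N_{K_v(P)/K_v}f_i(P)$ is a norm from the completion of $L_i$, so the symbol vanishes.

The classes of rational divisors form a subgroup of $J(K_v)$, and the quotient is killed by the degree of any divisor on $C_{K_v}$. As $n\alpha_i(\chi)=0$, the class $\alpha_i(\chi)$ is orthogonal to all of $J(K_v)$.
\end{proof}

We call a prime $v$ of $K$ \emph{admissible} if it is unramified in $M$ and $C$ has a flat projective model $\mathcal C$ over $\OO_v$ such that:
\begin{enumerate}
\item the special fibre is geometrically integral;
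\item the points of the conjugates of $D_1$ and $D_2$ reduce to smooth points of the special fibre;
\item the reductions of the conjugates of $D_1$ are disjoint from those of the conjugates of $D_2$.
\end{enumerate}

\begin{lemma}\label{adm}
If $v$ is admissible, then $\alpha_1$ and $\alpha_2$ vanish at $v$. More precisely, let $K'$ be a completion of $M$ above $v$. There are a divisor $Z$ of degree zero on $C_{K'}$, disjoint from the conjugates of $D_2$, and functions $\phi_\sigma\in K'(C)^*$ such that
$$\fa_\sigma-(\sigma-1)Z=\dv\phi_\sigma\qquad(\sigma\in\Gal(K'/K_v)),$$
and such that $f_2(Z)$ and all the $\phi_\sigma(hD_2)$, $h\in G$, are units of $K'$.
\end{lemma}

\begin{proof}
Let $\OO'$ be the ring of integers of $K'$. The scheme $\mathcal C_{\OO'}$ is normal and its special fibre is an integral principal divisor. By (2), the closures of the conjugates of $D_i$ are Cartier divisors. After multiplying $f_i$ by a constant, which does not change its values on divisors of degree zero, its divisor on $\mathcal C_{\OO'}$ is the closure of $ND_i$.

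By (1), line bundles of degree zero are parametrized by a smooth group scheme $\Pic^0_{\mathcal C/\OO_v}$ with connected fibres \cite[\S9.3]{BLR}. Lang's theorem and Hensel's lemma give
$$H^1\big(\Gal(K'/K_v),\Pic^0_{\mathcal C/\OO_v}(\OO')\big)=0 .$$
The closures $\overline\fa_\sigma$ define a cocycle in this group. Since $\mathcal C(\OO')\neq\emptyset$, we obtain a line bundle $\mathcal L$ of degree zero on $\mathcal C_{\OO'}$ with $\OO(\overline\fa_\sigma)\simeq\sigma\mathcal L\otimes\mathcal L^{-1}$. So $\alpha_1$ vanishes at $v$, and so does $\alpha_2$ by symmetry.

Let $R$ be the finite Galois stable set of reductions of the points of the conjugates of $D_2$. Trivializing $\mathcal L$ near $R$, write $\mathcal L=\OO(\mathcal Z)$ with $\mathcal Z$ a Cartier divisor whose support misses $R$. Let $Z$ be its generic fibre, and choose $\phi_\sigma$ with divisor $\overline\fa_\sigma-(\sigma-1)\mathcal Z$ on $\mathcal C_{\OO'}$. By (3), $\phi_\sigma$ is invertible along $R$. Likewise $f_2$ is invertible along the support of $\mathcal Z$. This gives the last assertion.
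\end{proof}

\subsection{The formula}

Fix distinct primes $v_1,\dots,v_r$ of $K$, unramified in $M$, such that the Frobenius of $v_k$ is $(g_k,g_k)$, and a prime $\fp_k$ of $M$ above each $v_k$. Define $b_k:G\times G\to\Z$ by
$$b_k(g,h)=\begin{cases}1&\text{if } h\in\langle g_k\rangle\text{ and }g=g_kh,\\ -1&\text{if } h\in\langle g_k\rangle\text{ and }g=h,\\ 0&\text{otherwise.}\end{cases}$$
This function is invariant under translation by the decomposition group $\langle(g_k,g_k)\rangle$. So there exist elements $u$ with
\begin{equation}\label{val}
\ord_{\fp_k}\big((g,h)u\big)=b_k(g,h)\qquad\text{for all }(g,h)\in G\times G.
\end{equation}
All row sums and column sums of $b_k$ are zero. Hence the norms of such an element to $L_1$ and to $L_2$ are units above $v_k$.

\begin{theorem}\label{CT}
In the situation of \S\ref{setup}, assume that:
\begin{enumerate}
\item each $v_k$ is admissible and $u$ satisfies \eqref{val};
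\item for every other place $v$, either $v$ is admissible and $u$ is a unit above $v$, or $v$ splits in at least one of $L_1,L_2$ and both $\alpha_1,\alpha_2$ vanish at $v$.
\end{enumerate}
Then $\alpha_1,\alpha_2$ take values in $\Sha(J)$ and, up to a global sign, their Cassels--Tate pairing is
$$\langle\alpha_1(\chi),\alpha_2(\psi)\rangle=\sum_{k=1}^r n_k\,\tilde\chi(g_k)\,\tilde\psi(g_k)\mod\Z .$$
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{adm}. We recall the definition of the pairing by divisors \cite[\S12]{PS}, writing $\overline K^*$ additively. Two divisors of degree zero with disjoint supports, one of which is principal, are paired by evaluating the corresponding function on the other divisor; this is unambiguous by Weil reciprocity. Cup products refer to this pairing. Choose a $2$-cochain $\varepsilon$ with values in $\overline K^*$ such that
$$d\varepsilon=d\fa\cup\fb-\fa\cup d\fb .$$
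For each place $v$, choose a divisor $Z_v$ of degree zero over $\overline K_v$, disjoint from the conjugates of $D_2$, such that $\fa-dZ_v$ takes principal values on the decomposition group. Then
$$\gamma_v=(\fa-dZ_v)\cup\fb-Z_v\cup d\fb-\varepsilon$$
is a $2$-cocycle, and the Cassels--Tate pairing is $\sum_v\inv_v\gamma_v$.

By \eqref{extends} and the Leibniz rule, we may take
$$\varepsilon(\sigma,\tau)=[\fa_\sigma,\sigma\fb_\tau].$$
If $v$ splits in $L_2$, then $\fb$ vanishes on the decomposition group, and $\gamma_v=0$. If $v$ splits in $L_1$, then $\fa$ vanishes there; we take $Z_v=0$ and again $\gamma_v=0$.

Every remaining place is admissible. There we take for $Z_v$ the divisor of Lemma \ref{adm}. The cocycle $\gamma_v$ is then inflated from the unramified extension $K'/K_v$, and its first two terms take unit values. Its invariant depends only on the integral cocycle $\ord\gamma_v=-\ord\varepsilon$. It is therefore zero when $u$ is a unit above $v$.

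Finally let $v=v_k$. Extend $B=\ord_{\fp_k}[\,\cdot\,,\cdot\,]$ to a $\Q$-bilinear form. It is invariant under the decomposition group, satisfies $B(gD_1,hD_2)=b_k(g,h)$, and vanishes when one argument is $ND_1$ or $ND_2$. Put $\lambda(\tau)=-B(\xi,\fb_\tau)\in\Q$. As $d\fb$ takes values in $\Z\,ND_2$, formula \eqref{cochain} gives
$$d\lambda(\sigma,\tau)=-B(\sigma\xi,\sigma\fb_\tau)+B(\xi,\sigma\fb_\tau)=B(\fa_\sigma,\sigma\fb_\tau)=\ord\varepsilon(\sigma,\tau).$$
By definition of the invariant, $\inv_v\gamma_v$ is the value of $-\lambda$ at Frobenius, namely $B(\xi,\fb_{g_k})$ modulo $\Z$.

Now $B(\xi,hD_2)=0$ for $h\notin\langle g_k\rangle$, while for $h\in\langle g_k\rangle$
$$B(\xi,hD_2)=\tilde\chi(h^{-1}g_k^{-1})-\tilde\chi(h^{-1})\equiv-\tilde\chi(g_k)\mod\Z .$$
The coefficients of the $hD_2$ in $\fb_{g_k}$ are integers, and their sum over $h\in\langle g_k\rangle$ is
$$\sum_{h\in\langle g_k\rangle}\big(\tilde\psi(g_k)+\tilde\psi(h^{-1})-\tilde\psi(h^{-1}g_k)\big)=n_k\tilde\psi(g_k).$$
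Hence $\inv_{v_k}\gamma_{v_k}=-n_k\tilde\chi(g_k)\tilde\psi(g_k)$. Summing over $k$ gives the formula.
\end{proof}

\begin{corollary}\label{summand}
Under the same hypotheses, $G$ is a direct summand of $\Sha(J)$. If $G$ is cyclic of odd order, then $G\times G$ is a direct summand.
\end{corollary}

\begin{proof}
The right-hand side of the formula is a perfect pairing on $\widehat G$. So the map $\Sha(J)\to\Hom(\widehat G,\Q/\Z)$, $z\mapsto\langle z,\alpha_2(\cdot)\rangle$, composed with $\alpha_1$, is an isomorphism. This proves the first assertion.

In the cyclic case, let $\chi$ generate $\widehat G$ and put $z_i=\alpha_i(\chi)$. The pairing is antisymmetric \cite{Fl} and $n$ is odd, so $\langle z_i,z_i\rangle=0$, whereas $\langle z_1,z_2\rangle$ has order $n$. The map $(\Z/n\Z)^2\to\Sha(J)$ given by $z_1,z_2$, followed by $z\mapsto(\langle z,z_1\rangle,\langle z,z_2\rangle)$, is thus an isomorphism onto $(\frac1n\Z/\Z)^2$.
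\end{proof}

\section{Choice of the fields and of the parameters}

\subsection{The two abelian extensions}

We use the classical device, going back to Scholz, of making the ramified primes of one extension split in the other.

\begin{lemma}\label{fields}
The fields $L_1,L_2$ can be chosen so that:
\begin{enumerate}
\item the archimedean places, and the primes of residue characteristic at most $6n^4$, split in $M$;
\item there are coprime integers $m_1,m_2>1$ such that $L_i/K$ is ramified exactly at the primes dividing $m_i$, the primes dividing $m_1$ split in $L_2$, and the primes dividing $m_2$ split in $L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the set of rational primes at most $6n^4$. Choose distinct primes $\ell_1,\dots,\ell_r\notin S$, unramified in $K$ and split in $\Q(\zeta_{2n},\sqrt[n]{q}:q\in S)$. Let $m_1$ be their product. Let $L_1$ be the compositum of $K$ with the subfields of degree $n_k$ of $\Q(\zeta_{\ell_k})$. These subfields are real, and the primes of $S$ split in them.

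Define $m_2$ and $L_2$ in the same way from new primes $\ell'_k\equiv1\bmod m_1$, replacing $S$ by $S\cup\{\ell_1,\dots,\ell_r\}$. The splitting conditions hold by construction. The inertia groups at the $2r$ chosen primes show that $\Gal(M/K)=G\times G$.
\end{proof}

From now on these fields and the primes $v_k$ are fixed. Condition (1) will be used as follows. If $v$ does not split in $M$, then $v\nmid2n$, and a non-zero polynomial of degree at most $6n^4$ over the residue field $k_v$ takes a non-zero value at some $k_v$-point.

\subsection{A sieve}

\begin{lemma}\label{sieve}
Let $W\subset\A^m_K$ be closed of codimension at least $2$, and let $\mathcal W$ be its closure over $\OO_K$. Let $\Sigma$ be the set of primes of $K$ above a sufficiently large finite set of rational primes. For $v\in\Sigma$, let $U_v\subset K_v^m$ be a non-empty open set. Then the set of $z\in K^m$ which lie in $U_v$ for $v\in\Sigma$, and which are integral with reduction outside $\mathcal W$ at every prime $v\notin\Sigma$, is not thin.
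\end{lemma}

\begin{proof}
After scaling by an integer supported on $\Sigma$ and shrinking the $U_v$, the conditions on $\Sigma$ are congruences on $\OO_K^m\simeq\Z^{m[K:\Q]}$. In these coordinates, the inverse images of the conjugates of $W$ form a $\Q$-subvariety of codimension at least $2$. It suffices to avoid it modulo every rational prime $q$ not below $\Sigma$. The local densities are $1-O(q^{-2})$, and are positive because $\Sigma$ is large. By Ekedahl's sieve (\cite{Ek}, \cite[Lemmas 20 and 21]{PS}), the integral points satisfying all these conditions have as density the product of the local densities, which is positive. The integral points of a thin set have density zero \cite[\S13.1]{Se}.
\end{proof}

\subsection{Monodromy}

Fix an embedding $K\subset\C$.

\begin{lemma}\label{spec}
Consider a smooth projective family of curves of genus $g\geq1$ over a dense open set $U\subset\A^m_K$, with topological monodromy group $\Gamma\subset\Sp_{2g}(\Z)$. Assume that for each prime $p\mid n$ the closure $\Gamma_p$ of $\Gamma$ in $\Sp_{2g}(\Z_p)$ is open. Then every subset of $K^m$ which is not thin contains infinitely many points of $U$, with pairwise geometrically non-isomorphic fibres, at which the Jacobian has Mumford--Tate group $\GSp_{2g}$ and $p$-adic Galois image containing $\Gamma_p$ for all $p\mid n$.
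\end{lemma}

\begin{proof}
Outside a thin set, the $p$-adic Galois image of the fibre equals the image of the arithmetic fundamental group of $U$ \cite[\S10.6]{Se}, and so contains $\Gamma_p$. An open subgroup of the Galois image lies in the $\Q_p$-points of the Mumford--Tate group \cite{De82}. That group therefore contains $\Sp_{2g}$, hence equals $\GSp_{2g}$. Since $\Gamma$ is infinite, the family is not isotrivial. So each geometric isomorphism class occurs only over a proper closed subset of $U$, which is thin.
\end{proof}

The next lemma shows that ordering the roots of our polynomials does not shrink the monodromy group.

\begin{lemma}\label{pi1}
Let $X\to Y$ be a finite surjective morphism of irreducible complex varieties, with $Y$ smooth. If some point of $Y$ has a single preimage, then $\pi_1(X)\to\pi_1(Y)$ is surjective.
\end{lemma}

\begin{proof}
Lift the map to the connected covering $Y'\to Y$ corresponding to the image of $\pi_1(X)$. The lift is proper, so its image is an analytic subset of full dimension, and is all of $Y'$. Hence $Y'\to Y$ has a fibre with one point.
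\end{proof}

\section{Hyperelliptic curves}

This section contains the proof of Theorem A. Here $G=\langle g_1\rangle$ is cyclic of odd order $n\geq3$.

\subsection{The family}

Let $L_0\subset M$ be the fixed field of the diagonal of $G\times G$. The prime $v_1$ splits in $L_0$.

\begin{lemma}\label{const}
There is an element $u\in L_0^*$ which satisfies \eqref{val}, is congruent to $1$ at all primes dividing $m_1m_2$, and is a unit above every prime $v\neq v_1$ not split in $M$. Moreover one can assume that $c=N_{L_0/K}(u)$ is different from $1$.
\end{lemma}

\begin{proof}
Condition \eqref{val} says that the part of the ideal $(u)$ above $v_1$ is $\fq'\fq^{-1}$, for two specified primes $\fq,\fq'$ of $L_0$. The inertia groups of $M/K$ lie in $G\times1$ or $1\times G$, so $M/L_0$ is unramified at all places. Both $\fq$ and $\fq'$ have Artin symbol $(g_1,g_1)$ in this extension.

Choose a prime $\mathfrak r$ of $L_0$ of degree one over $K$, not above $v_1$ or $m_1m_2$, in the ray class of $\fq\fq'^{-1}$ modulo $m_1m_2$. Its Artin symbol in $M/L_0$ is trivial, so the prime of $K$ below it splits in $M$. Take for $u$ a generator of $\mathfrak r\fq'\fq^{-1}$ congruent to $1$ modulo $m_1m_2$. Then $c$ has valuation $1$ at the prime below $\mathfrak r$.
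\end{proof}

Note that $c$ is a unit at every prime not split in $M$, including $v_1$, and that $c\equiv1$ at the primes dividing $m_1m_2$. Put $t=(m_1/m_2)^e$, where $e$ is a large integer chosen below.

The parameters are $(\theta_1,\theta_2)\in L_1\times L_2=\A^{2n}(K)$, with coordinates given by bases of integral elements. Let $F_i(x)=N_{L_i/K}(x-\theta_i)$, and let $C\subset\PP^1\times\PP^1$ be the curve of bidegree $(n,2)$
\begin{equation}\label{hyp}
F_1(x)(w-1)(w-c)=t\,F_2(x)\,w .
\end{equation}
Its discriminant with respect to $w$ is $P_+P_-$, where
$$P_\pm=tF_2+(1\pm\sqrt c)^2F_1 .$$
For large $e$, both $P_\pm$ have degree $n$. When $P_+P_-$ is squarefree, $C$ is the smooth hyperelliptic curve $y^2=P_+(x)P_-(x)$, of genus $n-1$. We set
$$f_1=w,\quad D_1=(\theta_1,0)-(\theta_1,\infty),\qquad f_2=\frac{w-c}{w-1},\quad D_2=(\theta_2,c)-(\theta_2,1).$$
Then $\dv f_i=ND_i$ and $f_1(D_2)=f_2(D_1)=c$. Each factor of $G\times G$ maps isomorphically onto $\Gal(L_0/K)$, so both norms of $u$ in \eqref{norms} equal $c$. We are in the situation of \S\ref{setup}.

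\subsection{The local conditions}

\begin{lemma}\label{Aram}
Assume that $C$ is smooth and that $\theta_1,\theta_2$ are integral at $v$. If $v\mid m_1$ and $|t|_v<|\disc F_1|_v^2$, or if $v\mid m_2$ and $|t|_v^{-1}<|\disc F_2|_v^2$, then $\alpha_1$ and $\alpha_2$ vanish at $v$.
\end{lemma}

\begin{proof}
The curve has a divisor of degree $2$, so Lemma \ref{ram} is available. Let $P=(x,w)$ be a closed point of $C_{K_v}$. We read \eqref{hyp} in homogeneous coordinates of maximal absolute value $1$.

Suppose $v\mid m_1$. Then $v$ splits in $L_2$, and only $\alpha_1$ is in question. If $w\equiv1$, then $f_1(P)$ is an $n$-th power, as $v\nmid n$. Otherwise, since $c\equiv1$, the equation gives $|F_1(x)|\leq|t|<|\disc F_1|^2$. As $F_1$ is monic, $x$ is integral, and Hensel's lemma gives a root of $F_1$ in $K_v(P)$. So $L_1$ embeds in $K_v(P)$.

Suppose $v\mid m_2$. If $w$ is not a unit, then $f_2(P)\equiv1$ is an $n$-th power. If $w$ is a unit, then $|F_2(x)|\leq|t|^{-1}$, and $L_2$ embeds in $K_v(P)$ in the same way.
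\end{proof}

\begin{lemma}\label{Aadm}
Let $v\nmid m_1m_2$ be a prime not split in $M$. Assume that $C$ is smooth, that $\theta_1,\theta_2$ are integral at $v$, that $\Res(F_1,F_2)$ is a unit at $v$, and that at least one of $c-1$ and $\disc F_2$ is a unit at $v$. Then $v$ is admissible.
\end{lemma}

\begin{proof}
Use the model \eqref{hyp}; the elements $2,c,t$ are units. The reductions of $F_1,F_2$ are coprime, so the special fibre has no component $x=\mathrm{const}$. The reductions of $P_+,P_-$ span the same pencil as $F_1,F_2$, hence are coprime binary forms of odd degree $n$. Their product is not a square, and so the special fibre is geometrically integral.

At a conjugate of $(\theta_1,0)$, the derivative of the equation with respect to $w$ is, up to sign, a conjugate of the unit $tF_2(\theta_1)$. The involution $w\mapsto c/w$ takes care of $(\theta_1,\infty)$. At the points of the conjugates of $D_2$, the derivative with respect to $w$ is a unit if $c-1$ is, and the derivative with respect to $x$ is a unit if $\disc F_2$ is. Finally, $\{0,\infty\}$ and $\{1,c\}$ remain disjoint modulo $v$.
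\end{proof}

\begin{proposition}\label{Athin}
For large $e$, the parameters for which $C$ is smooth and the hypotheses of Theorem \ref{CT} hold form a set which is not thin.
\end{proposition}

\begin{proof}
Over $\overline K$, the conjugates $g\theta_1$, $h\theta_2$ are coordinates on the parameter space. Let $W$ be the union of the pairwise intersections of the $n^2$ hyperplanes $g\theta_1=h\theta_2$. It is defined over $K$ and has codimension $2$. Apply Lemma \ref{sieve}, with $\Sigma$ containing $v_1$, the primes dividing $m_1m_2$, and those where $c-1$ is not a unit. Take $\Sigma$ so large that this description of $W$ also holds modulo every $v\notin\Sigma$.

For $v\in\Sigma$ we require $\theta_1,\theta_2$ to be integral at $v$. If $v\mid m_1m_2$, we add the inequality of Lemma \ref{Aram}, which is an open condition, non-empty for large $e$. If $v\nmid m_1m_2$ is not split in $M$, we require that $\Res(F_1,F_2)\disc F_2$ be a unit. This is possible because it is a non-zero polynomial of degree at most $2n^2$ on $(\OO_{L_1}\times\OO_{L_2})\otimes k_v$.

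Take a point provided by Lemma \ref{sieve}, outside the proper closed set where $C$ is singular. Let $v\notin\Sigma$ have Frobenius $(\varphi_1,\varphi_2)\neq1$. If $g\theta_1\equiv h\theta_2$ modulo a prime above $v$, then also $\varphi_1g\theta_1\equiv\varphi_2h\theta_2$, and the point would reduce into $\mathcal W$. So $\Res(F_1,F_2)$ is a unit at $v$.

By Lemma \ref{Aadm}, every unramified prime not split in $M$ is now admissible. Lemma \ref{const} gives the conditions on $u$ at these primes, and Lemma \ref{Aram} treats the ramified primes. All other places split in $M$.
\end{proof}

\subsection{Genericity}

\begin{proposition}\label{Amon}
The monodromy group of the family \eqref{hyp} contains the principal congruence subgroup of level $2$ of $\Sp_{2n-2}(\Z)$.
\end{proposition}

\begin{proof}
Let $Y$ be the space of pairs $(F_1,F_2)$ of monic complex polynomials of degree $n$ with $P_+P_-$ squarefree. The map $(F_1,F_2)\mapsto(P_+,P_-)$ identifies $Y$ with the space of all pairs of polynomials of degree $n$ with fixed leading coefficients and squarefree product. So the monodromy over $Y$ contains the image of the pure braid group on $2n$ strands. By A'Campo \cite{AC}, this image is the congruence subgroup of level $2$.

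Our parameter space is obtained from $Y$ by ordering the roots of $F_1$ and $F_2$. The point $(x^n,(x-1)^n)$ lies in $Y$ and has a single preimage. Lemma \ref{pi1} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
The congruence subgroup of level $2$ is dense in $\Sp_{2g}(\Z_p)$ for odd $p$. Apply Lemma \ref{spec} to the set of Proposition \ref{Athin}. This gives (2) and (3), and Corollary \ref{summand} gives (1).
\end{proof}

\section{Curves on a quadric}

We now prove Theorem B. The group $G$ is arbitrary, of order $n\geq2$.

\subsection{The family}

The parameters are four elements $u_{ij}\in M$, for $i,j\in\{0,1\}$, and $(n-1)^2$ elements of $K$. Put
$$a_{ij}=N_{M/L_1}(u_{ij}),\qquad a'_{ij}=N_{M/L_2}(u_{ij}).$$
Define a polynomial $\Phi(x,y)$ of bidegree $(n,n)$ as follows:
\begin{itemize}
\item for $i=0,1$, the coefficient of $x^{ni}$ is $N_{L_1/K}(a_{i0}+a_{i1}y)$;
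\item for $j=0,1$, the coefficient of $y^{nj}$ is $N_{L_2/K}(a'_{0j}+a'_{1j}x)$;
\item the coefficients of $x^ky^l$, for $0<k,l<n$, are the remaining parameters.
\end{itemize}
The four \emph{edge polynomials} above are compatible, since both prescriptions give the \emph{corner coefficient} of $x^{ni}y^{nj}$ the value $N_{M/K}(u_{ij})$.

Let $C\subset\PP^1\times\PP^1$ be the curve $\Phi=0$. When it is smooth and the $u_{ij}$ are non-zero, we set $f_1=-x$, $f_2=-y$ and
$$D_1=\Big(0,-\frac{a_{00}}{a_{01}}\Big)-\Big(\infty,-\frac{a_{10}}{a_{11}}\Big),\qquad
D_2=\Big(-\frac{a'_{00}}{a'_{10}},0\Big)-\Big(-\frac{a'_{01}}{a'_{11}},\infty\Big).$$
Then $\dv f_i=ND_i$, and \eqref{norms} holds with
$$u=\frac{u_{00}u_{11}}{u_{01}u_{10}} .$$

Work for a moment over $\C$, or over $\overline{k_v}$ with $v$ unramified in $M$. Let $X$ be the open set of the parameter space where the $u_{ij}$ are invertible. Let $Y$ be the space of polynomials of bidegree $(n,n)$ with non-zero corner coefficients. Let $X'\to Y$ be the finite surjective map obtained by ordering the roots of the four edge polynomials.

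\begin{lemma}\label{section}
The map $X\to Y$ factors through a map $X\to X'$ which has a section and whose fibres all have the same dimension.
\end{lemma}

\begin{proof}
Each $u_{ij}$ is now an $n\times n$ matrix with non-zero entries, and $a_{ij},a'_{ij}$ are the vectors of its row products and column products. The homomorphism $u_{ij}\mapsto(a_{ij},a'_{ij})$ onto the torus
$$T=\Big\{(a,a')\in\mathbb G_m^n\times\mathbb G_m^n:\ \textstyle\prod a=\prod a'\Big\}$$
has a section: take matrices whose entries are $1$ outside the first row and the first column.

Apart from the interior coefficients, a point of $X'$ consists of the four corner coefficients and, for each edge, the vector of negatives of the roots, whose product is the ratio of the two adjacent corner coefficients. These data form a torus $T'$. The map $T^4\to T'$ is the homomorphism given by the products $\prod a_{ij}$ and the ratios $a_{i0}/a_{i1}$, $a'_{0j}/a'_{1j}$. It also has a section. On each edge, take the denominator of the ratio to be $(\kappa,1,\dots,1)$, where $\kappa$ is its corner coefficient; the numerator is then determined and has the required product. So $X\to X'$ is the product of a split surjection of tori with the identity of an affine space.
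\end{proof}

\subsection{The local conditions}

\begin{lemma}\label{Bram}
For $v\mid m_1m_2$ there is a non-empty open set of parameters over $K_v$ such that $\alpha_1$ and $\alpha_2$ vanish at $v$ for every smooth member $C/K$ with parameters in this set.
\end{lemma}

\begin{proof}
By symmetry assume $v\mid m_1$, so that $v$ splits in $L_2$. Choose $s_1,s_2\in(M\otimes K_v)^*$ close to $1$ such that $a=N_{M/L_1}(s_1)$ and $a'=N_{M/L_2}(s_2)$ each have $n$ distinct conjugates. With $u_{ij}=s_2^is_1^j$ and suitable interior coefficients, the polynomial is
$$\Phi_0=N_{L_2/K}(1+a'x)\cdot N_{L_1/K}(1+ay).$$
The first factor has simple roots in $K_v$. So the curve $\Phi_0=0$ has smooth $K_v$-points, and all nearby curves have $K_v$-points.

Let $\Phi$ be close to $\Phi_0$, and let $P=(x,y)$ be a closed point of $\Phi=0$. In normalized homogeneous coordinates $|\Phi_0(P)|$ is small, uniformly in $P$. Hence one of the $2n$ linear factors of $\Phi_0$ is small at $P$. If it is a factor in $x$, then $-x\equiv1$, so $f_1(P)$ is an $n$-th power. If it is a factor in $y$, Krasner's lemma shows that $K_v(P)$ contains a conjugate of $a$. Since the conjugates of $a$ are distinct, each of them generates the completion of $L_1$. Lemma \ref{ram} applies.
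\end{proof}

Observe that an unramified prime $v$ is admissible as soon as $\Phi$ is integral at $v$ with unit corner coefficients, and its reduction defines a geometrically integral curve which is smooth along the \emph{boundary} $\{x=0,\infty\}\cup\{y=0,\infty\}$.

\begin{lemma}\label{Badm}
Let $v\nmid m_1m_2$ be a prime not split in $M$. There is a non-empty open set of parameters over $K_v$ on which $v$ is admissible, and on which $u$ satisfies \eqref{val} if $v=v_k$ and is a unit above $v$ otherwise.
\end{lemma}

\begin{proof}
If $v=v_k$, fix $u^*\in M^*$ satisfying \eqref{val} at $v_k$. Otherwise put $u^*=1$. The two norms of $u^*$ are units above $v$, and reduce to a point of $T$. Write $u_{00}=u^*u'$, and let $u'$ and all the other parameters be integral at $v$. Then $\Phi$ is integral, and its reduction is a polynomial function, of degree at most $n^2$, of the reductions of these parameters. Translation by a point of $T$ does not affect surjectivity in Lemma \ref{section}, so the image of this polynomial map over $\overline{k_v}$ contains $Y$.

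The discriminant of forms of bidegree $(n,n)$ is a primitive integral polynomial of degree $6n^2-8n+4$, which vanishes on singular curves in every characteristic. Its product with the four corner coefficients therefore pulls back to a non-zero polynomial of degree at most $6n^4$ over $k_v$. Choose a residue class where it does not vanish. There the special fibre is smooth, the corner coefficients are units, and so $u',u_{01},u_{10},u_{11}$ are units.
\end{proof}

\begin{proposition}\label{Bthin}
The parameters for which $C$ is smooth and the hypotheses of Theorem \ref{CT} hold form a set which is not thin.
\end{proposition}

\begin{proof}
In $Y$, the curves which split into two curves of bidegrees $(k,l)$ and $(n-k,n-l)$ have codimension $k(n-l)+l(n-k)\geq2$. The curves singular at a point of the boundary have codimension at least $3-1=2$. By Lemma \ref{section}, the inverse image in $X$ of these two loci has codimension at least $2$. Let $W$ be the union of its closure with the locus where two different conjugates of the same $u_{ij}$ vanish.

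Apply Lemma \ref{sieve}, with $\Sigma$ containing the $v_k$ and the primes dividing $m_1m_2$. Take $\Sigma$ so large that $\mathcal W$ contains the corresponding loci modulo every $v\notin\Sigma$. At the primes of $\Sigma$ not split in $M$, use the open sets of Lemmas \ref{Bram} and \ref{Badm}. Discard the proper closed set where $C$ is singular or some $u_{ij}$ is not invertible.

Let $v\notin\Sigma$ be a prime not split in $M$. If a conjugate of $u_{ij}$ vanished modulo a prime above $v$, so would its image under Frobenius, and the point would reduce into $\mathcal W$. So the $u_{ij}$, and hence $u$, are units above $v$. As the point avoids $\mathcal W$, the special fibre is geometrically integral and smooth along the boundary. Thus $v$ is admissible. All the remaining places split in $M$.
\end{proof}

\subsection{Genericity}

\begin{proposition}\label{Bmon}
For every prime $p$, the monodromy group of the family has open closure in $\Sp_{2g}(\Z_p)$ and acts absolutely irreducibly on $H_1(C,\mathbb F_p)$.
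\end{proposition}

\begin{proof}
Restrict $X\to X'\to Y$ to the open set of $Y$ of smooth curves. The first map has a section, so it is surjective on fundamental groups. The variety $X'$ is irreducible, being an image of $X$. For general $H$ of bidegree $(n-2,n-2)$, the curve
$$(1+x)^n(1+y)^n+xyH(x,y)=0$$
is smooth: by Bertini's theorem off the boundary, and by inspection at its four boundary points. It has a single preimage in $X'$. By Lemma \ref{pi1}, our monodromy group is that of the complete linear system $|\OO(n,n)|$.

Since $\PP^1\times\PP^1$ is simply connected, the vanishing cycles of a Lefschetz pencil generate $H_1(C,\Z)$. They are conjugate up to sign, and the monodromy group contains the associated transvections \cite[Chapters 2 and 3]{Vo}. Openness is the theorem of Kazhdan and Margulis \cite[Th\'eor\`eme 5.10]{De74}.

Let $V\neq0$ be an invariant subspace of $H_1(C,\overline{\mathbb F}_p)$. The intersection form is non-degenerate, so some element of $V$ pairs non-trivially with a vanishing cycle. By the Picard--Lefschetz formula $V$ contains this cycle. It then contains all vanishing cycles, and is the whole space.
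\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Lemma \ref{spec} to the set of Proposition \ref{Bthin}. Proposition \ref{Bmon} gives (2) and (3), and Corollary \ref{summand} gives (1).
\end{proof}

\end{document}
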